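\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\usepackage[paper=a4paper,left=27mm,right=27mm,top=30mm,bottom=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Mod}{\mathrm{Mod}^{\pm}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\cY}{\mathcal{Y}}

\title[Automorphisms of Burnside quotients of surface groups]{The question of Coulon and Sela on automorphisms of Burnside quotients of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic surface, and let $n$ be a large odd number. Coulon and Sela suggested that the kernel of the outer action of the mapping class group on $\Gamma/\Gamma^n$ is generated by the $n$th powers of Dehn twists. We prove this, with a bound on $n$ that does not depend on the genus. For $n$ large in terms of the genus, it follows that $\Out(\Gamma/\Gamma^n)$ is the quotient of the extended mapping class group by these powers, and so is finitely presented. We also determine the kernel for surfaces with boundary, where $\Gamma/\Gamma^n$ is a free Burnside group, and in particular for the Artin action of the braid group on $B(m,n)$.
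\end{abstract}

\maketitle

\section{Introduction}

In their work on equations in periodic groups, R.~Coulon and Z.~Sela \cite[\S1]{CS} raised the following question and predicted a positive answer: \textit{Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least $2$, and let $n$ be a large odd number. Is the kernel of the map from the mapping class group to $\Out(\Gamma/\Gamma^n)$ generated by the $n$th powers of Dehn twists?}

This is part of the general problem of deciding what an automorphism of a group still fixes in a periodic quotient. At one extreme is Mazurov's Problem~17.70 in \cite{KN}. It was answered by V.\,S.~Atabekyan \cite{At}, who showed that a cyclic permutation of an odd number $m\ge3$ of free generators fixes no nontrivial element of the free Burnside group of rank $m$ and large prime period. The question above is at the other extreme: it asks which automorphisms fix everything, up to conjugation. We answer it, for surfaces with or without boundary.

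Let $S$ be a compact connected orientable surface of negative Euler characteristic, and let $\Gamma=\pi_1(S)$. Denote by $\Mod(S)$ the group of isotopy classes of all homeomorphisms of $S$; the boundary need not be fixed pointwise. Let $\DT^n(S)$ be the normal subgroup generated by the $n$th powers of Dehn twists.

\begin{thm}\label{main}
There exists $n_0$ such that, for every odd $n\ge n_0$, the kernel of the natural homomorphism $\Mod(S)\to\Out(\Gamma/\Gamma^n)$ is $\DT^n(S)$. The same number $n_0$ works for all closed surfaces.
\end{thm}

Here $\Gamma^n$ is generated by the $n$th powers of all elements of $\Gamma$. If $S$ has boundary, then $\Gamma$ is free of some rank $m\ge2$, and $\Gamma/\Gamma^n$ is the free Burnside group $B(m,n)$. The groups $\Gamma/\Gamma^n$ are infinite for large odd $n$, by the theorem of Novikov and Adian \cite{A} in the free case and by that of Ol'shanskii \cite{O} in general.

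For closed $S$, let $\Gamma(n)$ be the quotient of $\Gamma$ by the $n$th powers of simple closed curves only.

\begin{cor}\label{dnb}
If $S$ is closed and $n$ is odd and sufficiently large in terms of $S$, then
$$\Out(\Gamma/\Gamma^n)\cong\Mod(S)/\DT^n(S)\cong\Out(\Gamma(n)).$$
In particular, $\Out(\Gamma/\Gamma^n)$ is finitely presented.
\end{cor}

\begin{cor}\label{braid}
Let $m\ge3$, and let $n$ be odd and sufficiently large in terms of $m$. The kernel of the Artin action of the braid group on $m$ strands on $B(m,n)$ is generated by the $n$th powers of Dehn twists of the punctured disk, the boundary twist included.
\end{cor}

Automorphisms induced on periodic quotients have mostly been studied by fixing the automorphisms first and then taking $n$ large. In this way Coulon \cite{C13} found free subgroups in $\Out(B(m,n))$, and Coulon and Hilion \cite{CH} proved that exponentially growing automorphisms of free groups induce automorphisms of infinite order. To find a kernel one must fix $n$ and control all automorphisms at once.

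Coulon and Sela \cite{CS} proved that, for closed $S$ and large odd $n$, the homomorphism in Theorem~\ref{main} is onto. Coulon, Sisto and Wilton \cite{CSW} obtained the second isomorphism of Corollary~\ref{dnb} for the multiples $n$ of a certain integer, using the work of Dahmani \cite{Da} and of Dahmani, Hagen and Sisto \cite{DHS} on $\DT^n(S)$. The group $\Gamma(n)$ is virtually torsion-free \cite{CSW}, and their argument does not apply to its periodic quotient $\Gamma/\Gamma^n$. We do not treat even exponents here, nor the kernel of the action of the whole group $\Out(F_m)$ on $B(m,n)$.

The \emph{twisting} $\tw(\Lambda)$ of a geodesic lamination $\Lambda$ is, roughly, the largest number of times that a leaf runs along a closed geodesic; see Section~\ref{s3}. We deduce Theorem~\ref{main} from the following result.

\begin{thm}\label{lam}
Let $n$ be odd and sufficiently large, and let $\varphi\in\Mod(S)$ have trivial image in $\Out(\Gamma/\Gamma^n)$. If $\Lambda$ is a nonempty geodesic lamination with $\tw(\Lambda)\le n/100$ and $\tw(\varphi\Lambda)\le 3n/5$, then $\Lambda$ and $\varphi\Lambda$ have a common leaf.
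\end{thm}

It matters that $3/5>1/2$, because powers of twists can reduce the twisting only to about $n/2$. Words whose powers have exponents below $n/2-\xi$, for a constant $\xi$, are covered by Coulon's criterion \cite{C18}. At exponent $n/2$ the situation changes. For instance, the word $(u^lv)^q(u^{l-n}v)^{n-q}$ considered in \cite{C18} is trivial in the periodic quotient, although $l$ and $q$ may both be close to $n/2$. We show that leaves of a lamination cannot behave in this way: all leaves crossing a closed geodesic wind around it in the same direction, and this property survives in every rank of the construction of $\Gamma/\Gamma^n$. As in the key lemma of \cite{At}, a relator that shares a long piece with one of our special words turns out to be special itself.

Section~\ref{s2} recalls the construction of $\Gamma/\Gamma^n$. In Section~\ref{s3} we reduce the twisting of a mapping class modulo $\DT^n(S)$. Section~\ref{s4} formulates three properties of leaves, which are proved by induction on the rank in Sections~\ref{s5} and~\ref{s6}. Theorem~\ref{lam} is proved in Section~\ref{s7}, and Theorem~\ref{main} and its corollaries in Section~\ref{s8}.

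\section{Construction of the periodic quotient}\label{s2}

Fix a hyperbolic metric on $S$ with geodesic boundary, and let $\Omega\subseteq\mathbb{H}^2$ be the universal cover. A geodesic space is $\delta$-hyperbolic if its triangles are $\delta$-slim.

Suppose that $(X,d)$ is a metric space, $\cY$ is a family of subsets of $X$, and $\lambda>0$. A \emph{connector of size $s$} from $x$ to $y$ is a sequence $x=z_0,\dots,z_s=y$ in which any two consecutive points are at distance at most $1/\lambda$ or lie in a common set $Y\in\cY$. A step of the second kind is a \emph{jump along $Y$}. We write $s(x,y)$ for the least size of a connector from $x$ to $y$.

We use the construction of Delzant and Gromov \cite{DG} in the form given by Coulon.

\begin{lem}[{cf. \cite[\S\S5--6]{C14}, \cite[\S\S3--4]{C18}}]\label{dg}
There are absolute constants $\delta,\kappa\ge1$ with the following property. For every $\lambda_0\in(0,1)$ there are $\lambda\in(0,\lambda_0)$, $\varepsilon>0$, $\Delta>0$ and $n_1$ such that, for every odd $n\ge n_1$, the group $\Gamma/\Gamma^n$ is the direct limit of a sequence of epimorphisms $\Gamma=\Gamma_0\to\Gamma_1\to\cdots$ with kernels $K_j\le\Gamma_j$, and the following hold.
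\begin{enumerate}
\item $\Gamma_j$ acts by isometries on a $\delta$-hyperbolic geodesic space $(X_j,d_j)$, and there are equivariant $\lambda$-Lipschitz maps $f_j\colon X_j\to X_{j+1}$. The space $X_0$ is $\Omega$ with its metric multiplied by a factor at most $1$.
\item There is a $\Gamma_j$-invariant family $\cY_j$ of subsets of $X_j$. Each $Y\in\cY_j$ is at Hausdorff distance at most $\kappa$ from a bi-infinite geodesic $L_Y$. Its stabilizer is generated by a loxodromic element $h_Y$ that is not a proper power and has stable translation length $t_Y\in[\varepsilon,\kappa]$. Every other member of $\cY_j$ projects to a subset of $L_Y$ of diameter at most $\Delta$.
\item $K_j$ is generated by the elements $h_Y^n$, $Y\in\cY_j$. If $1\ne k\in K_j$ and $x\in X_j$, then for some $Y\in\cY_j$ the projections of $x$ and $kx$ to $L_Y$ are at distance at least $0.9\,nt_Y$.
\item For $x,y\in X_j$, put $\bar s(x,y)=\min_{k\in K_j}s(x,ky)$. Then
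$$\bar s(x,y)/\kappa-\kappa\le d_{j+1}(f_jx,f_jy)\le\kappa\,\bar s(x,y).$$
\end{enumerate}
The numbers $\lambda,\varepsilon,\Delta,n_1$ also work for every finite cover of $S$ with the lifted metric.
\end{lem}

The members of $\cY_j$ are the cylinders of the short primitive loxodromic elements of $\Gamma_j$. The space $X_{j+1}$ is obtained from $\lambda X_j$ by attaching cones of a fixed radius along them and dividing by $K_j$, and item~4 restates the definition of its metric by chains. Item~3 is the Greendlinger lemma of \cite[\S3]{C18}; see also \cite{De} and \cite[\S5]{DGO}. The constants depend on the initial action only through bounds for its hyperbolicity constant, for the overlaps of axes and for its injectivity radius, and these bounds pass to subgroups.

We call a constant \emph{absolute} if it depends only on $\delta$ and $\kappa$. The symbol $O(1)$ denotes a quantity bounded in terms of $S,\lambda,\varepsilon,\Delta$, but independently of $n$, of $j$ and of the laminations considered. The exponent $n$ is always chosen last.

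When $j$ is fixed, we write $X,d,\cY,K$ for $X_j,d_j,\cY_j,K_j$. For $Y\in\cY$ and $x\in X$, let $p_Y(x)\in\mathbb{R}$ be the coordinate of a nearest point of $L_Y$, measured in units of $t_Y$ in the direction of $h_Y$. Thus $p_Y(h_Y^ax)=p_Y(x)+a+O(1)$ for all $a\in\mathbb{Z}$. The \emph{width} $w_Y(A)$ of a set $A\subseteq X$ is the diameter of $p_Y(A)$.

\begin{lem}[{cf. \cite[Proposition~2.6]{KR}}]\label{kr}
If $\lambda\kappa\le1$ and $\lambda\delta\le1$, there is an absolute constant $\kappa_1$ such that
$$s(x,z)+s(z,y)\le s(x,y)+\kappa_1$$
whenever $z$ is within $1/\lambda$ of a geodesic $[x,y]$ in $X$.
\end{lem}

Indeed, $s$ is the metric obtained from $\lambda X$ by coning off uniformly quasiconvex sets, and geodesics of $\lambda X$ stay uniformly close to geodesics of the coned space.

\begin{lem}\label{rot}
Let $Y\in\cY$.
\begin{enumerate}
\item If $|p_Y(x)-p_Y(y)|\ge0.9n$, then $d(x,ry)<d(x,y)-1$ for one of the elements $r=h_Y^{\pm n}$.
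\item If a connector of size $O(1)$ from $x$ to $y$ has no jump along $Y$, then $p_Y(x)=p_Y(y)+O(1)$. If it has such a jump, then for every $r\in\langle h_Y\rangle$ there is a connector of the same size from $x$ to $ry$.
\item If $g\in K$ and $gY\ne Y$, then for some $Z\in\cY\setminus\{Y,gY\}$ the sets $p_Z(Y)$ and $p_Z(gY)$ are at distance at least $0.9n-O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $\theta=|p_Y(x)-p_Y(y)|$. By hyperbolicity, $d(x,y)=d(x,Y)+\theta t_Y+d(Y,y)+O(1)$. For the appropriate $r$, the distance $d(x,ry)$ is at most the same expression with $|\theta-n|$ in place of $\theta$.

(2) A step that is not a jump along $Y$ changes $p_Y$ by $O(1)$. For the second assertion, apply $r$ to all points that follow the jump.

(3) Choose $y\in Y$ with $p_Y(y)$ within $O(1)$ of $p_Y(gY)$. Multiplying $g$ on the right by a power of $h_Y^n$, we may assume that $p_{gY}(gy)$ is within $n/2+O(1)$ of $p_{gY}(Y)$. Lemma~\ref{dg}(3) gives $Z$ with $|p_Z(y)-p_Z(gy)|\ge0.9n$, and our choices exclude $Z=Y$ and $Z=gY$.
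\end{proof}

\section{Twisting of geodesic laminations}\label{s3}

In this section the bounds $O(1)$ depend only on $S$. An element $1\ne c\in\Gamma$ is \emph{primitive} if it is not a proper power. We denote its oriented axis by $A_c$ and its translation length by $|c|$. A \emph{period} of $A_c$ is a subarc of length $|c|$.

For a complete geodesic $\ell\subset\Omega$, let $|\tw_c(\ell)|$ be the length of the orthogonal projection of $\ell$ to $A_c$, divided by $|c|$. If $\ell$ crosses $A_c$, we orient it from the left side of $A_c$ to the right side, and give $\tw_c(\ell)$ the sign of the direction in which its projection moves.

The \emph{leaves} of a geodesic lamination $\Lambda$ on $S$ are always regarded as lines in $\Omega$. They form a closed $\Gamma$-invariant family of pairwise disjoint geodesics. We put $\tw(\Lambda)=\sup|\tw_c(\ell)|$, taken over all leaves $\ell$ and all primitive $c$. The following facts are standard; compare \cite[\S3]{Mi}.

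\begin{lem}\label{plane}
Let $b,c\in\Gamma$ be primitive.
\begin{enumerate}
\item If $A_b$ and $A_c$ stay within distance $2$ along a length greater than $|b|+|c|+O(1)$, then they coincide. The distance from a point $z$ to $A_c$ is at most the Gromov product $(c^{-1}z,cz)_z$ plus $O(1)$.
\item A geodesic $\ell$ stays within $1/2$ of $A_c$ along $|\tw_c(\ell)|-O(1)$ periods. If it crosses $A_c$, this run is centered at the crossing point. Conversely, if $\ell$ stays within $O(1)$ of $A_c$ along $t$ periods, then $|\tw_c(\ell)|\ge t-O(1)$.
\item A leaf $\ell$ of a lamination with $|\tw_c(\ell)|>1$ crosses $A_c$. The signed twistings of two leaves of one lamination that cross $A_c$ differ by at most $1$.
\item If $c$ does not represent a simple closed curve, then $|\tw_c(\ell)|=O(1)$ for every leaf $\ell$ of a lamination.
\item If $\ell$ and $\ell'$ cross $A_c$, then $|\tw_c(\ell)-\tw_c(\ell')|$ changes by $O(1)$ when $\ell,\ell',c$ are replaced by their images under a lift of any homeomorphism of $S$.
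\end{enumerate}
\end{lem}
\begin{proof}
Items 1 and 2 follow from plane hyperbolic geometry and the positivity of the systole.

If $\ell$ does not cross $A_c$ and $|\tw_c(\ell)|>1$, then the endpoints of $\ell$ and $c\ell$ are linked. If $\ell$ and $\ell'$ both cross $A_c$, the number of integers $a$ for which $c^a\ell'$ crosses $\ell$ differs from $|\tw_c(\ell)-\tw_c(\ell')|$ by at most $1$. This gives item~3. It also gives item~5, since this number depends only on the linking of endpoints.

For item~4, let $uA_c$ cross $A_c$ at $z$. By item~1 the two axes diverge within $O(1)$ periods of $z$. If $|\tw_c(\ell)|$ were large, suitable leaves $c^a\ell$ and $uc^{a'}\ell$ would follow these two axes for many periods on both sides of $z$, and hence would cross.
\end{proof}

For the rest of this section, assume that $S$ is not a pair of pants. Fix the attracting laminations $\Lambda_1,\Lambda_2$ of two independent pseudo-Anosov classes. They are minimal, and their common stabilizer in $\Mod(S)$ is finite \cite{Iv}. Fix also simple closed geodesics $\beta_1,\dots,\beta_r$ that fill $S$.

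\begin{lem}\label{pa}
We have $\tw(\Lambda_i)=O(1)$. Every lift of a curve $\beta_i$ has twisting $O(1)$ about every axis that it crosses.
\end{lem}
\begin{proof}
The second assertion follows from Lemma~\ref{plane}(1). Let $\Lambda_i^-$ be the repelling lamination that corresponds to $\Lambda_i$. The associated Teichm\"uller geodesic is periodic, so it stays in a compact part of moduli space. By \cite{Ra}, the twistings of $\Lambda_i$ and $\Lambda_i^-$ about every essential simple closed curve therefore differ by $O(1)$. If these twistings were unbounded, leaves of $\Lambda_i$ and $\Lambda_i^-$ would stay close along arbitrarily long arcs. The two laminations would then have a common leaf, which is false. The remaining curves are covered by Lemma~\ref{plane}(3),(4).
\end{proof}

\begin{lem}\label{norm}
For large $n$, every coset of $\DT^n(S)$ in $\Mod(S)$ contains an element $\varphi$ with $\tw(\varphi\Lambda_i)\le3n/5$ for $i=1,2$.
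\end{lem}
\begin{proof}
Choose $\varphi$ in the coset so that the total length of the geodesics $\varphi\beta_1,\dots,\varphi\beta_r$ is least. Suppose that a leaf of $\varphi\Lambda_i$ has twisting greater than $3n/5$ in absolute value about $c$. By Lemma~\ref{plane}(3),(4), the curve $c$ is simple and not peripheral, so some $\varphi\beta_k$ crosses it. By Lemmas~\ref{plane}(5) and~\ref{pa}, all lifts of the curves $\varphi\beta_k$ that cross $A_c$ have twistings of the same sign and of absolute value at least $3n/5-O(1)$.

Let $\alpha$ be one of these curves that crosses $c$. Around each crossing point, take the subarc of $\alpha$ of length $0.54\,n|c|$ centered at that point. These subarcs run within $1/2$ of $c$, by Lemma~\ref{plane}(2). They are pairwise disjoint: otherwise the full runs, which are longer, would overlap along many periods, contrary to Lemma~\ref{plane}(1).

Let $T$ be the Dehn twist about $c$. One of the classes $T^{\pm n}$, the same for all $\alpha$, inserts at each crossing point $n$ turns around $c$ in the direction opposite to the run. The modified subarc is homotopic, relative to its endpoints, to a path of length at most $0.46\,n|c|+O(1)$. Hence this class shortens every $\varphi\beta_k$ that crosses $c$, and it fixes the others. This contradicts the choice of $\varphi$.
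\end{proof}

\section{Leaves in the approximating spaces}\label{s4}

We call a lamination \emph{reduced} if its twisting is at most $3n/5$, and \emph{untwisted} if its twisting is at most $n/100$. The maps $f_j$ give equivariant $1$-Lipschitz maps $\Omega\to X_j$, by means of which we apply $d_j$, $s$ and $p_Y$ to points of $\Omega$. Let $N_j$ be the kernel of $\Gamma\to\Gamma_j$. Translating a leaf by an element of $N_j$ does not change its image in $X_j$. For points $x,y$ of a leaf, $[x,y]$ denotes the arc of the leaf between them.

A \emph{$q$-line} in $X_j$ is a continuous path $\mathbb{R}\to X_j$ such that both of its rays are unbounded and each compact subarc is within Hausdorff distance $q$ of every geodesic joining its endpoints. Put $e=2q+2\delta$. Since quadrilaterals are $2\delta$-slim, we have the following.
\begin{itemize}
\item[$(*)$] If two points $x,y$ of a $q$-line are within $R$ of another $q$-line, then every point between them at distance greater than $R+e$ from $x$ and $y$ is within $e$ of the second line.
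\end{itemize}

The \emph{contact set} of two leaves is the set of points of $\Omega$ within distance $1$ of both. Given a constant $D$, we say that two leaves are \emph{contiguous in rank $j$} if their contact set has $d_j$-diameter at least $D$. Contiguity in rank $j+1$ implies contiguity in rank $j$.

\begin{lem}\label{ind}
There are absolute constants $q$ and $D$ such that, for a suitable $\lambda$ and all sufficiently large odd $n$, the following hold for every $j\ge0$.
\begin{itemize}
\item[$(Q_j)$] Every leaf of a reduced lamination is a $q$-line in $X_j$.
\item[$(A_j)$] Let $\ell,\ell'$ be leaves of the same reduced lamination, or let one of them belong to a reduced lamination and the other to an untwisted one. Suppose that $x,y\in\ell$ are within $d_j$-distance $e$ of $\ell'$. Then there is $g\in N_j$ such that every $z\in[x,y]$ with $d_j(z,x),d_j(z,y)\ge D$ is within distance $1$ of $g\ell'$ in $\Omega$.
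\item[$(B_j)$] Let $\ell_0,\dots,\ell_k$, where $1\le k\le4$, be leaves of a reduced lamination such that consecutive ones are contiguous in rank $j$. If $\ell_k=g\ell_0$ with $g\in N_j$, then $g=1$.
\end{itemize}
\end{lem}

The constants are chosen in the order $q,D,\lambda,n$. The requirements on $q$ and $D$ are given in the proofs in Section~\ref{s6}. We then take $1/\lambda$ larger than $4D$ and than the finitely many constants, depending only on $S$, $q$, $\delta$ and $\kappa$, that occur below.

For $j=0$, property $(Q_0)$ holds when $q\ge\delta$, and $(B_0)$ is trivial. Property $(A_0)$ holds with $g=1$ as soon as $D$ exceeds $e$ by an absolute constant, since geodesics of $\mathbb{H}^2$ that fellow-travel approach each other exponentially. In the next two sections we fix $j$, assume $(Q_j)$, $(A_j)$ and $(B_j)$, and prove these properties in rank $j+1$.

We shall use $(A_j)$ in two ways. First, if $d_j(x,y)\ge4D$, then $\ell$ and $g\ell'$ are contiguous in rank $j$. Second, by $(*)$, if an arc of $\ell$ stays within $O(1)$ of $\ell'$ in $X_j$, then after we remove pieces of $d_j$-diameter $O(1)$ from its ends, it stays within $1$ of an $N_j$-translate of $\ell'$ in $\Omega$.

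\section{Leaves that run along a relator}\label{s5}

By hyperbolicity, $p_Y$ is monotone along a $q$-line up to an error $O(1)$. If the width of the line is large, the line runs within an absolute distance of $Y$ over all of its projection, except for $O(1)$ at each end. We first show that such a run comes from a run along a closed geodesic of $S$.

\begin{lem}\label{one}
Let $\ell$ be a leaf of a reduced lamination, and let $Y\in\cY$ satisfy $w_Y(\ell)\ge n/1000$. There is a primitive element $c\in\Gamma$ that maps to $h_Y$ and has the following properties.
\begin{enumerate}
\item The image of $A_c$ lies within $1/\lambda-3$ of $Y$. Along a positively oriented subarc of $A_c$ of $a$ periods, $p_Y$ increases by $a+O(1)$.
\item The leaf $\ell$ crosses $A_c$, and $w_Y(\ell)=|\tw_c(\ell)|+O(1)$.
\item For some $u\in\mathbb{R}$, the set $p_Y(\ell)$ is within Hausdorff distance $O(1)$ of the interval with endpoints $u$ and $u+\tw_c(\ell)$. Let $x\in\Omega$ be within $1$ of $\ell$, with $d(x,Y)\ge1/\lambda$. Then $p_Y(x)=u+O(1)$ if $x$ is to the left of $A_c$, and $p_Y(x)=u+\tw_c(\ell)+O(1)$ if $x$ is to the right.
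\end{enumerate}
In particular, for all $Y\in\cY$ we have $w_Y(\ell)\le3n/5+O(1)$ for leaves of reduced laminations, and $w_Y(\ell)\le n/10$ for leaves of untwisted ones.
\end{lem}
\begin{proof}
Take an arc of $\ell$ of finite width $w\ge n/2000$ that runs within an absolute distance of $Y$. Let $h\in\Gamma$ be a preimage of $h_Y$. In $X$ this arc stays within $O(1)$ of $h\ell$. By $(A_j)$ there are $c\in N_jh$ and a subarc $J$ of width $w-O(1)$ that lies within $1$ of $c\ell$ in $\Omega$. The element $c$ is primitive because $h_Y$ is not a proper power.

The segment $c^{-1}J$ lies within $1$ of $\ell$. In $X$, its endpoints are within $O(1)$ of the corresponding endpoints of $J$. By $(Q_j)$, it therefore follows $\ell$ in the same direction as $J$. Parametrize $\ell$ by arc length. There is a number $\tau$ such that $c^{-1}\ell(t)$ is within an absolute distance of $\ell(t-\tau)$ for all $\ell(t)\in J$. The arc between $\ell(t-\tau)$ and $\ell(t)$ has $d$-diameter $O(1)$, since its endpoints are $O(1)$ apart in $X$.

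Removing pieces of width $O(1)$ from the ends of $J$, we obtain an arc $J'$ such that, for $\ell(t)\in J'$, the points $c^{\pm1}\ell(t)$ are within an absolute distance of $\ell(t\pm\tau)$. By Lemma~\ref{plane}(1), $J'$ lies within a distance of $A_c$ that depends only on $S$. Moreover, $J'$ follows at least one full period of $A_c$, and that period has $d$-diameter $O(1)$. Item~1 follows by equivariance and the choice of $\lambda$.

By item~1, the arc $J'$ follows $A_c$ for $w-O(1)$ periods. Hence $w\le|\tw_c(\ell)|+O(1)\le3n/5+O(1)$. So $w_Y(\ell)$ is finite, and we may assume from the start that $w=w_Y(\ell)-O(1)$. Conversely, the run of $\ell$ along $A_c$ has width $|\tw_c(\ell)|+O(1)$, by item~1 and Lemma~\ref{plane}(2). Together with Lemma~\ref{plane}(3), this proves item~2.

It follows that the two rays of $\ell$ before and after this run have width $O(1)$. A point $x$ as in item~3 is at distance at least $3$ from $A_c$ in $\Omega$. It is therefore within $1$ of the ray that lies on its own side of $A_c$. This proves item~3.
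\end{proof}

The next lemma is the main point of the proof. Two leaves might be expected to cover a whole relator, each running along half of it. This does not happen if they are joined away from the relator.

\begin{lem}\label{three}
Let $\ell_1,\dots,\ell_k$, where $k\in\{2,3\}$, be leaves of a reduced lamination, and let $Y\in\cY$. Suppose that, for each $t<k$, the leaves $\ell_t$ and $\ell_{t+1}$ are contiguous in rank $j$ and their contact set contains a point $x_t$ with $d(x_t,Y)\ge1/\lambda$. Then
$$w_Y(\ell_1\cup\dots\cup\ell_k)\le0.65\,n.$$
\end{lem}
\begin{proof}
Put $w_t=w_Y(\ell_t)$. We first consider two special cases:
\begin{itemize}
\item[(a)] $k=2$ and $w_1,w_2\ge n/1000$; here we put $w'=0$;
\item[(b)] $k=3$, $w_1,w_3\ge n/100$ and $w_2<n/1000$; here we put $w'=w_2$.
\end{itemize}
We claim that in both cases $p_Y(\ell_1)$ and $p_Y(\ell_k)$ are at Hausdorff distance at most $w'+O(1)$.

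Let $c_1$ and $c_k$ be the elements given by Lemma~\ref{one} for $\ell_1$ and $\ell_k$. The numbers $p_Y(x_1)$ and $p_Y(x_{k-1})$ differ by at most $w'+O(1)$. They are within $O(1)$ of an end of $p_Y(\ell_1)$ and of an end of $p_Y(\ell_k)$, respectively. Choose a leaf $\ell^*=c_1^a\ell_1$ whose projection is centered at $p_Y(x_1)$, up to $O(1)$. This projection overlaps each of $p_Y(\ell_1)$ and $p_Y(\ell_k)$ along a length of at least $n/3000$.

The leaves $\ell_1$ and $\ell^*$ run together along $A_{c_1}$, so they are contiguous in rank $j$. By $(A_j)$, there is $g\in N_j$ such that $\ell_k$ stays within $1$ of $g\ell^*$ over their common projection, except for $O(1)$ at its ends. Thus consecutive members of the sequence
$$\ell_1,\ \dots,\ \ell_k,\ g\ell^*,\ g\ell_1$$
are contiguous in rank $j$. The sequence has $k+1\le4$ steps, so $g=1$ by $(B_j)$. Hence $A_{c_1}$ and $A_{c_k}$ stay within distance $2$ along at least $n/3000-O(1)$ periods of each. By Lemma~\ref{plane}(1) they coincide. Both elements are primitive and map to $h_Y$, so $c_1=c_k$; call this element $c$.

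The points $x_1$ and $x_{k-1}$ lie on the same side of $A_c$. In case (a) they are equal. In case (b) they are at distance at least $3$ from $A_c$ and within $1$ of $\ell_2$, so it suffices to see that $\ell_2$ does not cross $A_c$. If it did, Lemma~\ref{plane}(2),(3) and Lemma~\ref{one}(1),(2) would give $w_2\ge w_1-O(1)$, which is false.

By Lemma~\ref{plane}(3), the signed numbers $\tw_c(\ell_1)$ and $\tw_c(\ell_k)$ differ by at most $1$. By Lemma~\ref{one}(3), the intervals $p_Y(\ell_1)$ and $p_Y(\ell_k)$ therefore extend from $p_Y(x_1)$ and $p_Y(x_{k-1})$ in the same direction and by the same length, up to $O(1)$. This proves the claim.

Now consider the general case. The projections of consecutive leaves are within $O(1)$ of each other, and each has diameter at most $3n/5+O(1)$.

If $w_2\ge n/1000$, then each neighbor of $\ell_2$ either has width less than $n/1000$ or, by case (a), has the same projection as $\ell_2$ up to $O(1)$.

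If $w_2<n/1000$, then either case (b) applies, or at most one of the leaves has width at least $n/100$.

In every case the total width is at most $3n/5+n/50+O(1)\le0.65\,n$.
\end{proof}

\section{The inductive step}\label{s6}

By $(Q_j)$ and the choice of $\lambda$, the inequality of Lemma~\ref{kr} holds whenever $x,z,y$ lie in this order on a leaf of a reduced lamination.

\begin{lem}\label{stepQ}
Property $(Q_{j+1})$ holds.
\end{lem}
\begin{proof}
Let $\ell$ be a leaf of a reduced lamination. Its rays have infinite $s$-diameter. Indeed, suppose that $x,y\in\ell$ and $s(x,y)\le M$. A geodesic from $x$ to $y$ lies in a neighborhood, of radius depending on $M$, of at most $M$ sets, each of which is a member of $\cY$ or has diameter at most $1/\lambda$. Since $w_Y(\ell)\le0.65n$ for all $Y$, this bounds $d(x,y)$ in terms of $M$ and $n$. But the rays of $\ell$ are unbounded in $X$.

We may therefore choose successive points $x_a$, $a\in\mathbb{Z}$, along $\ell$ with $s(x_a,x_{a+1})=\kappa_1+1$. By Lemma~\ref{kr},
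$$|a-b|\le s(x_a,x_b)\le(\kappa_1+1)|a-b|,$$
and the arcs $[x_a,x_{a+1}]$ have absolutely bounded $s$-diameter.

Next, we show that $\bar s(x,y)=s(x,y)$ for $x,y\in\ell$ whenever $\bar s(x,y)$ is at most a given absolute constant. Among the elements $k\in K$ with $s(x,ky)=\bar s(x,y)$, choose one for which $d(y,ky)$ is within $1$ of the infimum. Suppose that $k\ne1$. Lemma~\ref{dg}(3) gives $Y$ with $|p_Y(y)-p_Y(ky)|\ge0.9n$. Then $|p_Y(x)-p_Y(ky)|\ge n/4$, so a shortest connector from $x$ to $ky$ has a jump along $Y$. By Lemma~\ref{rot}(1),(2), one of the elements $h_Y^{\pm n}k$ contradicts the choice of $k$. Hence $k=1$.

By Lemma~\ref{dg}(4), the sequence $(x_a)$ is thus a local quasigeodesic in $X_{j+1}$ with absolute constants, on any prescribed absolute scale. By the local-to-global principle and the stability of quasigeodesics \cite[Ch.~3]{CDP}, the leaf $\ell$ is a $q$-line in $X_{j+1}$ for a constant $q\ge\delta$ that depends only on $\delta,\kappa,\kappa_1$. This fixes $q$.
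\end{proof}

\begin{lem}\label{stepB}
Property $(B_{j+1})$ holds, provided that $D>3\kappa$.
\end{lem}
\begin{proof}
By repeating a leaf if necessary, we may assume that $k=4$. Extend the sequence by $\ell_{t+4}=g\ell_t$. Choose points $x_t$ in the contact sets of $\ell_t$ and $\ell_{t+1}$ so that $x_{t+4}=gx_t$.

For every $Y\in\cY$, the $1/\lambda$-neighborhood of $Y$ has $d_{j+1}$-diameter at most $3\kappa<D$. So each contact set has a point outside this neighborhood. Consequently, Lemma~\ref{three} applies to any two or three consecutive leaves and to every member of $\cY$.

Suppose that $g\notin N_j$, so that its image in $K$ is nontrivial. Choose $Y$ with
\begin{equation}\label{big}
|p_Y(x_0)-p_Y(x_4)|\ge0.9n.
\end{equation}
Applying Lemma~\ref{three} to $\ell_2,\ell_3,\ell_4$ and to $\ell_1,\ell_2,\ell_3$, we see that $w_Y(\ell_1),w_Y(\ell_4)\ge n/5$. Hence $\ell_4$ comes within $O(1)$ of $Y$, and $\ell_5=g\ell_1$ comes within $O(1)$ of $gY$. If $gY\ne Y$, then Lemma~\ref{rot}(3) gives $Z$ with $w_Z(\ell_4\cup\ell_5)\ge0.9n-O(1)$, contrary to Lemma~\ref{three}. So $gY=Y$, and $g$ maps to a power of $h_Y$.

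Put $\theta_t=p_Y(x_t)-p_Y(x_{t-1})$. Then $\theta_{t+4}=\theta_t+O(1)$, and Lemma~\ref{three} gives
$$|\theta_t+\theta_{t+1}+\theta_{t+2}|\le0.65n+O(1).$$
Summing over $t=1,\dots,4$, we obtain $3|\theta_1+\dots+\theta_4|\le2.6n+O(1)$. This contradicts \eqref{big}. Therefore $g\in N_j$, and $g=1$ by $(B_j)$.
\end{proof}

\begin{lem}\label{stepA}
Property $(A_{j+1})$ holds if the absolute constant $D$ is large enough.
\end{lem}
\begin{proof}
Define the absolute constants
$$E=\kappa(e+\kappa)+3,\quad E_1=E+\kappa_1,\quad E_2=2E_1+\kappa_1+4,\quad E_3=E_1+E_2+\kappa_1.$$
We shall use the following observation.
\begin{itemize}
\item[$(**)$] Let $a,b\in\ell$ and $a',b'\in\ell'$ satisfy $s(a,a'),s(b,b')\le E$. Then every $z\in[a,b]$ with $s(z,a),s(z,b)>E_1$ is within $e$ of $\ell'$ in $X$.
\end{itemize}
Indeed, $z$ is within $q+2\delta$ of a geodesic joining $a$ to $a'$, $a'$ to $b'$, or $b'$ to $b$. Lemma~\ref{kr} excludes the first and the last possibilities.

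Now let $x,y\in\ell$ and $x',y'\in\ell'$ satisfy $d_{j+1}(x,x'),d_{j+1}(y,y')\le e$. We claim that, after $\ell'$ is replaced by an $N_{j+1}$-translate,
\begin{equation}\label{goal}
d(z,\ell')\le e\quad\text{for all }z\in[x,y]\text{ with }s(z,x),s(z,y)>E_3.
\end{equation}

By Lemma~\ref{dg}(4), there are pairs $k_0,k\in K$ with $s(x,k_0x')\le E$ and $s(y,ky')\le E$. Choose such a pair with $d(k_0y',ky')$ within $1$ of the infimum. Translating $\ell'$, we may assume that $k_0=1$. If $k=1$, then \eqref{goal} follows from $(**)$.

Let $k\ne1$, and choose $Y$ with $|p_Y(y')-p_Y(ky')|\ge0.9n$. Neither of the two connectors, from $x$ to $x'$ and from $y$ to $ky'$, has a jump along $Y$. Otherwise Lemma~\ref{rot}(1),(2) would allow us to multiply $k_0$ or $k$ by $h_Y^{\pm n}$ and decrease $d(k_0y',ky')$ by more than $1$. Hence
\begin{equation}\label{flip}
p_Y(x)=p_Y(x')+O(1),\qquad|p_Y(y)-p_Y(y')|\ge0.9n-O(1).
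\end{equation}
If one of the leaves belongs to an untwisted lamination, this contradicts Lemma~\ref{one}. So we may assume that $\ell$ and $\ell'$ belong to the same reduced lamination.

By Lemma~\ref{one} and \eqref{flip}, both $[x,y]$ and $[x',y']$ run along $Y$ over a width of at least $n/5$. Let $u\in[x,y]$ and $u'\in[x',y']$ be the endpoints of these runs on the side of $y$ and $y'$. They lie within $1/\lambda$ of $Y$, so $s(u,u')\le3$. Also, $w_Y([u,y])=O(1)$ and $w_Y([u',y'])=O(1)$.

\textit{Case 1: $s(x,u)\ge E_2$.} Choose $z_1,z_2\in[x,u]$ with $s(x,z_1)=s(z_2,u)=E_1+1$. By Lemma~\ref{kr}, the point $z_1$ precedes $z_2$, we have $s(z_1,z_2)\ge2$, and every point of $[z_1,z_2]$ is at $s$-distance at least $4$ from $u$. Thus $d(z_1,z_2)>1/\lambda\ge4D$, and $[z_1,z_2]$ avoids the $1/\lambda$-neighborhood of $Y$.

By $(**)$, applied to $x,u$ and $x',u'$, the points $z_1$ and $z_2$ are within $e$ of $\ell'$. By $(A_j)$, the leaf $\ell$ is contiguous in rank $j$ to an $N_j$-translate of $\ell'$, and the contact set meets $[z_1,z_2]$. Lemma~\ref{three} gives $w_Y(\ell\cup\ell')\le0.65n$, contrary to \eqref{flip}. So this case does not occur.

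\textit{Case 2: $s(x,u)<E_2$.} We make a new choice. Among the pairs $k_0\in\langle h_Y^n\rangle$, $k\in K$ with $s(y,ky')\le E$, take one with $d(k_0y',ky')$ within $1$ of the infimum. Translating $\ell'$ and its marked points, we again assume that $k_0=1$. This preserves the stated properties of $u'$ and of the run of $[x',y']$ along $Y$. If $k=1$, then $(**)$, applied to $u,y$ and $u',y'$, gives \eqref{goal}.

Suppose that $k\ne1$, and choose $Z$ with $|p_Z(y')-p_Z(ky')|\ge0.9n$. As before, the choice of the pair implies that $Z\ne Y$ and that the connector from $y$ to $ky'$ has no jump along $Z$. Hence
\begin{equation}\label{flip2}
p_Z(u)=p_Z(u')+O(1),\qquad|p_Z(y)-p_Z(y')|\ge0.9n-O(1).
\end{equation}
By Lemma~\ref{one}, both $[u,y]$ and $[u',y']$ run along $Z$. Since these arcs have $Y$-width $O(1)$, both $p_Y(u)$ and $p_Y(u')$ are within $O(1)$ of $p_Y(Z)$.

Let $\ell''$ be a translate of $\ell$, by a preimage of a power of $h_Y$, whose projection $p_Y(\ell'')$ is centered at $p_Y(u)$ up to $O(1)$. Then $\ell''$ runs along $Y$ together with each of $\ell$ and $\ell'$ over a width of at least $n/10-O(1)$. By $(A_j)$, we may replace first $\ell''$ and then $\ell'$ by $N_j$-translates so that consecutive members of the sequence $\ell,\ell'',\ell'$ are contiguous in rank $j$. Both contact sets contain points whose $p_Y$-values are at distance at least $n/20$ from $p_Y(Z)$. Such points are farther than $1/\lambda$ from $Z$. Lemma~\ref{three} gives $w_Z(\ell\cup\ell')\le0.65n$, contrary to \eqref{flip2}. This proves \eqref{goal}.

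Finally, let $D\ge\kappa(E_3+\kappa_1+3)$. We may assume that some $z\in[x,y]$ satisfies $d_{j+1}(z,x),d_{j+1}(z,y)\ge D$. Choose $x_1,y_1\in[x,y]$ with $s(x,x_1)=s(y_1,y)=E_3+1$. By Lemmas~\ref{dg}(4) and~\ref{kr}, every such $z$ lies between $x_1$ and $y_1$, at $s$-distance at least $2$ from both. In particular, $d(z,x_1),d(z,y_1)>1/\lambda\ge D$. By \eqref{goal}, the points $x_1$ and $y_1$ are within $e$ of $\ell'$ in $X$. Applying $(A_j)$ to them, we obtain $(A_{j+1})$.
\end{proof}

Lemmas~\ref{stepQ}--\ref{stepA} complete the proof of Lemma~\ref{ind}.

\section{Proof of Theorem~\ref{lam}}\label{s7}

\begin{proof}[Proof of Theorem~\ref{lam}]
Represent $\varphi$ by a homeomorphism, and choose a lift $\Phi\colon\Omega\to\Omega$ for which the induced automorphism $\varphi_*$ of $\Gamma$ acts as the identity on $\Gamma/\Gamma^n$. Since $\Gamma$ is finitely generated, there is $j$ such that $\varphi_*(\gamma)\gamma^{-1}\in N_j$ for all $\gamma\in\Gamma$. The continuous function $x\mapsto d_j(x,\Phi x)$ on $\Omega$ is then $\Gamma$-invariant, and hence bounded.

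Let $\ell$ be a leaf of $\Lambda$, and let $\ell'$ be the leaf of $\varphi\Lambda$ at finite Hausdorff distance from $\Phi(\ell)$. Then $\ell$ stays at bounded $d_j$-distance from $\ell'$. By $(Q_j)$, both leaves are $q$-lines in $X_j$. By $(*)$, every point of $\ell$ is therefore within $e$ of $\ell'$.

The lamination $\Lambda$ is untwisted and $\varphi\Lambda$ is reduced. By $(A_j)$, there are arbitrarily long arcs of $\ell$, each of which lies within distance $1$ of some leaf of $\varphi\Lambda$ in $\Omega$. Translate the midpoints of these arcs into a compact set and pass to a limit. We obtain a leaf of $\Lambda$ and a leaf of $\varphi\Lambda$ at bounded distance from each other. These two geodesics coincide.
\end{proof}

\section{Proof of Theorem~\ref{main} and its corollaries}\label{s8}

\begin{proof}[Proof of Theorem~\ref{main}]
The $n$th power of a Dehn twist inserts $n$th powers of loops into a path. Hence $\DT^n(S)$ lies in the kernel.

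Conversely, let $\varphi$ lie in the kernel, and suppose first that $S$ is not a pair of pants. By Lemma~\ref{norm}, we may multiply $\varphi$ by an element of $\DT^n(S)$ so that $\varphi\Lambda_1$ and $\varphi\Lambda_2$ are reduced. For large $n$, the laminations $\Lambda_1$ and $\Lambda_2$ are untwisted, by Lemma~\ref{pa}. By Theorem~\ref{lam}, the minimal laminations $\Lambda_i$ and $\varphi\Lambda_i$ have a common leaf, so they are equal. Thus $\varphi$ lies in the common stabilizer of $\Lambda_1$ and $\Lambda_2$, and has finite order. For a pair of pants, the whole group $\Mod(S)$ is finite.

The class $\varphi$ acts trivially on $H_1(S;\mathbb{Z}/n)$, and a class of finite order with this property is trivial when $n\ge3$. For closed $S$, such a class preserves the intersection form modulo $n$, and hence the orientation, so the assertion is Serre's lemma \cite[Ch.~6]{FM}. If $S$ has boundary, then $\Mod(S)$ embeds in $\Out(\Gamma)$, and the assertion follows from Minkowski's lemma and the torsion-freeness of the kernel of $\Out(F_m)\to\mathrm{GL}_m(\mathbb{Z})$ \cite{BT}. Hence $\varphi=1$, and the original class belongs to $\DT^n(S)$.

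It remains to check that $n_0$ does not depend on the genus in the closed case. Every closed orientable surface $S$ of genus at least $2$ is a finite cover of a fixed surface $S_0$ of genus $2$. Lift to $S$ the metric, the laminations $\Lambda_i$ and the curves $\beta_k$ chosen for $S_0$. The lifted laminations again belong to independent pseudo-Anosov classes, and the lifted curves fill $S$. The twisting of a geodesic about a primitive element of $\pi_1(S)$ is at most its twisting about the primitive root of that element in $\pi_1(S_0)$, and the systole does not decrease. So the constants of Section~\ref{s3} for $S_0$ work for $S$. The same is true of the constants in Lemma~\ref{dg}, and no others were used.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dnb}]
For large odd $n$, the map $\Mod(S)\to\Out(\Gamma/\Gamma^n)$ is onto \cite[\S1]{CS}. Together with Theorem~\ref{main}, this gives the first isomorphism.

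For all large $n$, the map $\Mod(S)\to\Out(\Gamma(n))$ is also onto, and its kernel contains $\DT^n(S)$ \cite[\S1.1]{CSW}. A mapping class that is inner on $\Gamma(n)$ is inner on the quotient $\Gamma/\Gamma^n$. By Theorem~\ref{main} it lies in $\DT^n(S)$, which gives the second isomorphism.

Finally, $\Mod(S)$ is finitely presented and contains only finitely many conjugacy classes of Dehn twists \cite{FM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{braid}]
Let $S$ be a disk with $m$ holes, with base point on the outer boundary. The $n$th powers of Dehn twists act trivially on $B(m,n)$. The kernel of the map from the braid group to $\Mod(S)$ is generated by the boundary twist $z$, which acts as conjugation by $(x_1\cdots x_m)^{\pm1}$.

By Theorem~\ref{main}, a braid that acts trivially on $B(m,n)$ is the product of $n$th powers of Dehn twists and of a power $z^a$. Then $z^a$ acts trivially as well. The center of $B(m,n)$ is trivial \cite{A}, so $(x_1\cdots x_m)^a=1$. Passing to the abelianization, we see that $n$ divides $a$.
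\end{proof}

\end{document}
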